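\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Par}{Par}

\begin{document}
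\title{The Zimmer program for ergodic volume-preserving smooth actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $C^\infty$ actions of higher rank semisimple Lie groups and their lattices on closed manifolds that preserve an ergodic volume. On an invariant open dense set of full volume, every such action is smoothly conjugate to an action by translations on a double coset space $K\backslash L/\Lambda$. We assume no hyperbolicity, invariant geometric structure, bound on the dimension or analyticity.

The main new tool applies to every group with property (T). If such a group preserves an ergodic volume, then the random walk averages of a continuous function approach its integral, up to any prescribed error, uniformly on an open set of almost full volume.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

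Let $G$ be a semisimple Lie group whose simple factors have real rank at least two. In his 1986 ICM address, Zimmer asked whether all ergodic volume-preserving actions of $G$ and of its lattices on closed manifolds come from algebraic constructions \cite{Z-ICM}. The evidence was his cocycle superrigidity theorem. It provides a measurable framing in which the derivative of the action is a representation of $G$, up to a compact group.

Katok and Lewis showed that one cannot ask for an algebraic model of the whole manifold, because algebraic actions can be blown up along closed orbits \cite{KL}; see also \cite{BF}. The expected answer since then has been that the action is algebraic on an invariant open dense set. We refer to \cite{Lab,Mar,Fi} for this circle of conjectures. In this paper we prove it for $C^\infty$ actions with an ergodic volume.

Much of the earlier work concerns low dimensions, where Brown, Fisher and Hurtado proved that there are only finite actions \cite{BFH}, or assumes uniform hyperbolicity. Goetze and Spatzier classified Cartan actions \cite{GS}. Brown, Rodriguez Hertz and Wang treated Anosov actions of lattices on nilmanifolds \cite{BRHW17}, and Lee and Maldonado treated volume-preserving Anosov actions of lattices on arbitrary closed manifolds \cite{LM}. Our starting point is the theorem of Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX}. It states that a volume-preserving action of $G$ which is totally partially hyperbolic and accessible is finitely covered by a bi-homogeneous action. Those two hypotheses are used to turn Zimmer's measurable framing into a continuous one. We show that the framing is always smooth on an open dense set.

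The closest result is due to Rodriguez Hertz and Wang \cite{RHW}, who recently obtained the classification on an open dense set for \emph{real-analytic} actions of lattices. They show that the formal linearizing charts given by superrigidity converge, so that a single typical point determines the structure on a whole neighborhood. For a $C^\infty$ action the charts are only formal, and the points where the measurable structure degenerates might be dense. The main task is to exclude this.

We do so by proving a theorem on random walks (Theorem \ref{thm:walk}). Consider a point very close to a generic point. The random walks from the two points stay together for a while and then separate. We show that the first walk nevertheless keeps almost the right statistics \emph{for all time}. The proof uses only property (T) and the invariant volume. The theorem gives high integrability of the measurable framing on an open set, and integration by parts along Lyapunov directions then gives weak derivatives.

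Several ingredients are borrowed. Averaging entropy over scales follows Hochman and Shmerkin \cite{HS}, and inequalities saying that a random walk does not lower dimension are central in the work of B\'enard and He \cite{BH}. Local forms of property (T) like Lemma \ref{lem:localT} were developed by Fisher and Margulis \cite{FM05}. The use of Lyapunov hyperplanes goes back to Katok and Spatzier \cite{KS}. In Section \ref{sec:flows}, the identification of the law of a displaced point and the constancy of the changes of chart are as in \cite{RHW}. Parallel transport along Lyapunov directions is used for regularity in \cite{LM}, and Sobolev spaces were brought to the subject by Zimmer \cite{Z-IHES}. In Section \ref{sec:model}, the coframe is as in \cite{RHW,LM}, and the argument that integrates it is a version of the circular ordering argument of \cite{DSVX}.

\section{Results}

\subsection{Bi-homogeneous actions}
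Throughout, $G$ is the group of real points of a connected, simply connected, semisimple algebraic group over $\R$, all of whose simple factors have real rank at least two. Every connected linear semisimple group without compact or rank one factors is finitely covered by such a group. We let $D$ be either $G$ or a lattice in $G$. A \emph{volume} on a closed manifold $M$ is a probability measure $\mu$ with a smooth positive density.

\begin{definition}
Let $L$ be a Lie group, not necessarily connected, and let $\Lambda\subset L$ be a lattice. Let $D\to L$ be a continuous homomorphism, and let $K\subset L$ be a compact subgroup commuting with its image. The action of $D$ on $K\backslash L/\Lambda$ by left translations is called \emph{bi-homogeneous}. The \emph{free locus} of $K\backslash L/\Lambda$ is the image of the open set on which $K$ acts freely. It is a smooth manifold.
\end{definition}

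\subsection{Rigidity for semisimple groups and their lattices}

\begin{theorem}\label{thm:main}
Let $D\curvearrowright M$ be a $C^\infty$ action on a closed manifold which preserves an ergodic volume $\mu$. Then there are a $D$-invariant open dense set $U\subset M$ with $\mu(U)=1$, a bi-homogeneous action $D\curvearrowright K\backslash L/\Lambda$, and an equivariant $C^\infty$ diffeomorphism from $U$ onto an open subset of the free locus of $K\backslash L/\Lambda$. This diffeomorphism sends $\mu$ to the Haar probability measure.
\end{theorem}

The same open set carries a smooth version of cocycle superrigidity. By a \emph{$D$-bundle} we mean a vector bundle over $M$ on which $D$ acts by bundle automorphisms covering the given action.

\begin{theorem}\label{thm:sections}
The set $U$ in Theorem \ref{thm:main} can be chosen so that every invariant measurable section of every smooth $D$-bundle agrees almost everywhere with a $C^\infty$ section over $U$.
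\end{theorem}

If the action is minimal, then $U=M$. Its image is compact and has full measure, so it is the whole model.

\begin{corollary}
A minimal $C^\infty$ action of $D$ on a closed manifold which preserves an ergodic volume is $C^\infty$ conjugate to a bi-homogeneous action.
\end{corollary}

\subsection{Random walks of Kazhdan groups}
Let $\Gamma$ be a discrete group with property (T), and let $\Sigma$ be a finite symmetric generating set containing the identity. For an action of $\Gamma$, put
\[
Pf(x)=\frac1{|\Sigma|}\sum_{s\in\Sigma}f(sx),\qquad A_T=\frac1T\sum_{t<T}P^t .
\]

\begin{theorem}\label{thm:walk}
Let $\Gamma$ act on a closed manifold $M$ by $C^1$ diffeomorphisms preserving an ergodic volume $\mu$. For every $f\in C(M)$ and $\ve>0$ there are an open set $O\subset M$ with $\mu(O)>1-\ve$ and an integer $T_0$ such that
\[
|A_Tf(x)-\mu(f)|<\ve\qquad\text{for every $x\in O$ and every $T\ge T_0$.}
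\]
\end{theorem}

The ergodic theorem and Egorov's theorem give this with a closed set in place of $O$. The content of the theorem is that $O$ is open.

\subsection{Questions}
Theorem \ref{thm:main} says nothing about $M\setminus U$, and ergodicity is used throughout its proof.

\begin{question}
Is $M\setminus U$ stratified by submanifolds? Does every volume-preserving $C^\infty$ action of $D$, ergodic or not, have a local algebraic model on an open dense set?
\end{question}

\section{Outline of the arguments}

Part 1 fixes notation and collects the results that we quote.

Part 2 proves Theorem \ref{thm:walk}. Suppose that a walk acquires the wrong statistics after a very long time. Until then, its occupation measure is almost stationary. An entropy inequality shows that this measure is almost invariant, even when it is examined at an exponentially small scale (Section \ref{sec:entropy}). Property (T) then shows that the walk spends most of its time at \emph{quiet} points, from which its law has stopped changing at that scale (Section \ref{sec:quiet}). We can cut out the quiet periods at the price of inserting exponentially small jumps. Repeating this at coarser and coarser scales, we obtain a walk which goes wrong in time $O(T)$ and has jumps of size $2^{-cT}$, where $T$ does not depend on the original time. The entropy inequality shows that such walks cannot start from most small cubes (Section \ref{sec:short}).

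Part 3 proves that invariant sections are regular. Theorem \ref{thm:walk} makes them locally $L^8$ on an open set (Section \ref{sec:moments}). Higher rank provides measure-preserving flows in all directions that are moved by the superrigidity representation (Section \ref{sec:flows}). We integrate by parts along these flows. The part of a test vector field in the remaining directions then has an integrable divergence, so it decomposes into curves. Averaging over the group controls invariant sections along those curves (Section \ref{sec:sobolev}).

Part 4 builds the model from a framing of finite smoothness. It then uses homogeneous dynamics on the model to obtain $C^\infty$ regularity on a single open set.

\section{Examples}

\begin{example}
The linear action of $\SL(n,\Z)$ on $\mathbb T^n$, $n\geq 3$, is bi-homogeneous, with $L=\SL(n,\Z)\ltimes\R^n$. Katok and Lewis replace the fixed point by a projective space and choose a smooth structure for which the volume stays smooth \cite{KL}. Here $U$ is the complement of the projective space, and the framing does not extend to $M$.
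\end{example}

\begin{example}
Let $\Lambda\subset G\times G$ be an irreducible cocompact lattice, and let $G$ act on $(G\times G)/\Lambda$ through the first factor. This action is ergodic but not accessible. The directions of the second factor cannot be reached along stable manifolds. Such directions are the reason for Lemma \ref{lem:central}.
\end{example}

\part{Background and preliminaries}

\section{Dynamical preliminaries}

\subsection{The random walk}
Let $\Gamma$, $M$ and $\mu$ be as in Theorem \ref{thm:walk}, and let $n=\dim M$. We embed $M$ in $\R^d$ and let $\kappa\ge2$ be a Lipschitz constant for the elements of $\Sigma$. Let $m$ be the uniform measure on $\Sigma$. The \emph{random walk} is $X_t=s_t\cdots s_1X_0$, where the $s_i$ are independent with law $m$. The operators $P$ and $A_T$ also act on measures. We write $|\lambda|$ for the total variation of a measure $\lambda$. The letter $C$ denotes constants that may change from line to line.

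By property (T) there is $\theta<1$ such that, in every unitary representation of $\Gamma$, the norm of $P$ on the orthogonal complement of the invariant vectors is at most $\theta$. Second order perturbation of the top eigenvalue of $e^{\varphi/2}Pe^{\varphi/2}$ on $L^2(\mu)$ gives $\theta_0>0$ such that
\begin{equation}\label{eq:LD}
\log\EE_\mu\exp\sum_{t<T}\varphi(X_t)\le C+T\big(\mu(\varphi)+C\mu(\varphi^2)\big)\qquad\text{whenever }\|\varphi\|_\infty\le\theta_0 .
\end{equation}

We compare measures at scale $2^{-k}$ using the norm
\[
\|\lambda\|_k=\sup\{\lambda(\varphi):\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le2^k\}.
\]
Suppose that $\lambda$ and $\lambda'$ are positive and $\|\lambda-\lambda'\|_k\le\ve$. By Kantorovich duality, after discarding mass at most $\ve$ from each, we can transport one to the other by displacements of size at most $2^{-k}$.

\subsection{Superrigidity}\label{sec:super}
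In the setting of Theorem \ref{thm:main}, put $\Gamma=D$ if $D$ is a lattice, and let $\Gamma$ be any lattice in $G$ otherwise. This group has property (T). By Moore's theorem, every ergodic probability-preserving action of $G$ is ergodic under $\Gamma$. Let $A\subset G$ be a connected maximal split torus. Every element of $A$ with a nontrivial component in each simple factor also acts ergodically \cite{Z-book}.

\begin{theorem}[Zimmer \cite{Z-book}, Fisher--Margulis \cite{FM03}]
Consider a cocycle over an ergodic probability-preserving action of $D$, with values in a real algebraic group and bounded on compact subsets of $D$. It is measurably cohomologous to $\pi(g)c(g,x)$, where $\pi$ is a continuous homomorphism of $G$ and $c$ takes values in a compact group commuting with $\pi(G)$.
\end{theorem}

Let $\mc E$ be a smooth $D$-bundle, put $\mc F=TM\oplus\mc E$, and fix $r\ge1$. Apply the theorem to the $r$-jets of the action together with the action on $\mc E$. The product of $\pi(G)$ with a commuting compact group acts completely reducibly on jets of functions, so it is linear in suitable coordinates. Passing to an ergodic component of the compact extension, we obtain:
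\begin{itemize}
\item a representation $\pi$ of $G$ on $W=V\oplus W_1$, and a compact group $K\subset\GL(V)\times\GL(W_1)$ commuting with $\pi(G)$;
\item an ergodic principal $K$-extension $p:Y\to M$;
\item measurable frames $\sigma_y:V\oplus W_1\to T_{p(y)}M\oplus\mc E_{p(y)}$, and $r$-jets of charts $\psi_y:(V,0)\to(M,p(y))$ with derivative $\sigma_y|_V$, such that
\[
g\sigma_y=\sigma_{gy}\pi(g),\qquad g\psi_y=\psi_{gy}\pi(g),\qquad\sigma_{yk}=\sigma_yk\qquad(g\in D,\ k\in K).
\]
\end{itemize}
A completely reducible group of affine maps has a fixed point. So the theorem also gives invariant measurable connections on $TM$ and $\mc E$. We denote their sum by $\nabla$.

We use three standard facts about a finite-dimensional representation of $G$.
\begin{itemize}
\item[(R1)] An equivariant measurable map from an ergodic probability-preserving $\Gamma$-space to the representation is almost everywhere equal to one $G$-fixed vector. This is the Borel density theorem \cite[Section 3.2]{Z-book}.
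\item[(R2)] A map which is equivariant under one ergodic element $b\in A$ is almost everywhere equal to one $b$-fixed vector. This follows from Poincar\'e recurrence.
\item[(R3)] A vector which is not fixed by $G$ tends to infinity almost surely under the random walk on $\Gamma$. This follows from Furstenberg's theorem on the top exponent \cite{Fu}, applied to each irreducible summand.
\end{itemize}

The \emph{suspensions} $\mc Y=(G\times Y)/\Gamma$ and $\mc M=(G\times M)/\Gamma$ are ergodic $G$-spaces fibered over $G/\Gamma$. We keep the notation $p:\mc Y\to\mc M$, and write $\bar\mu$ for the measure on $\mc M$. For $w=[g,y]$, put $\sigma_w=\sigma_y\pi(g)^{-1}$ and $\psi_w=\psi_y\pi(g)^{-1}$. These are frames and jets along the fibers of $\mc M$, and they are equivariant under all of $G$.

\subsection{Random walks on homogeneous spaces}

\begin{theorem}[Benoist--Quint]\label{thm:BQ}
Let $\Lambda$ be a lattice in a Lie group $L$. Let $\Gamma\to L$ be a homomorphism such that the Zariski closure of $\Ad\Gamma$ is connected and semisimple without compact factors. Let $Z\subset L/\Lambda$ be compact, and let $\nu$ be a limit of measures $A_{T_i}\delta_{x_i}$ with $x_i\in Z$ and $T_i\to\infty$. Then $\nu$ is a $\Gamma$-invariant probability measure, and $\nu(S)=0$ for every closed invariant set $S$ disjoint from $Z$.
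\end{theorem}

This combines four statements. There is no loss of mass \cite{BQ1}. Ergodic stationary measures are invariant and homogeneous \cite{BQ2}. Their supports form countably many orbits under the centralizer of $\Gamma$ \cite[Section 2]{BQ3}. Finally, if $N$ is such a support and $B$ is a compact subset of the centralizer with $BN\cap Z=\emptyset$, then $\nu(BN)=0$ \cite[Section 6]{BQ2}. The supports contained in $S$ are covered by countably many sets $BN\subset S$, so $\nu(S)=0$.

\section{Two averaging lemmas}

\begin{lemma}\label{lem:localT}
There are $r_0\ge1$, $C>0$ and a finite set $\Omega\subset\Gamma$ with the following property. Given points $(x_\gamma)_{\gamma\in\Gamma}$ in a Hilbert space, put
\[
E=\sum_{s\in\Sigma}\|x_s-x_e\|^2,\qquad
\Delta=\max_{\gamma,\gamma'\in\Omega}\big|\,\|x_{\gamma\gamma'}-x_\gamma\|^2-\|x_{\gamma'}-x_e\|^2\big|.
\]
Then $\sum_{s\in\Sigma}\big\|\sum_\gamma m^{*r_0}(\gamma)(x_{s\gamma}-x_\gamma)\big\|^2\le E/100+C\Delta$.
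\end{lemma}

\begin{proof}
Affine isometric actions of $\Gamma$ have fixed points. By the spectral gap, we can choose $r_0$ so that the left side is at most $E/200$ for every orbit of such an action. If the lemma fails, take a counterexample with $C=i$ and $\Omega$ the ball of radius $i$, and rescale it so that $E+i\Delta=1$. Along a subsequence the distances $\|x_\gamma-x_{\gamma'}\|$ converge to a left-invariant Hilbertian pseudometric. This pseudometric comes from an orbit of an affine isometric action. For that orbit $E\le1$ and the left side is at least $1/100$, a contradiction.
\end{proof}

A \emph{metric} on a continuous $\Gamma$-bundle is a continuous family of Euclidean norms. The Euclidean norms on one fiber form a symmetric space of nonpositive curvature. Thus two metrics define a continuous function $\dist(g,g')$ on $M$, and finitely many weighted metrics have a pointwise barycenter. We normalize the distance so that $g\mapsto\log|v|_g$ is $1$-Lipschitz for each $v\ne0$. This function is also convex. We refer to \cite{St} for the properties of barycenters.

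Fix a reference metric $g_0$. Let $\mc B_\ell g$ be the barycenter of the metrics $\gamma^*g$ with weights $m^{*\ell}(\gamma)$.

\begin{lemma}\label{lem:harmonic}
There is $C$, depending only on the bundle and $g_0$, with the following property. For every invariant probability measure $\nu$ and all $\ell,J\ge1$, there is a metric $g$ such that
\[
\dist(g,g_0)+\dist(\mc B_\ell g,g_0)\le CJ\ell,\qquad
\dist(g,\mc B_\ell^2g)\le C\ell,\qquad
\nu\big(\dist(g,\mc B_\ell^2g)\big)\le C\ell/\sqrt J .
\]
\end{lemma}

\begin{proof}
Put $g_i=\mc B_\ell^ig_0$. The map $\mc B_\ell$ does not increase the supremum of the distance, so $\dist(g_i,g_{i+1})\le C\ell$ for all $i$. The energy
\[
\mathsf E(g,g')=\sum_\gamma m^{*\ell}(\gamma)\,\nu\big(\dist(g,\gamma^*g')^2\big)
\]
is symmetric in $g$ and $g'$, and $\mathsf E(g_0,g_1)\le C\ell^2$. The variance inequality for barycenters gives
\[
\nu\big(\dist(g_i,g_{i+2})^2\big)\le\mathsf E(g_i,g_{i+1})-\mathsf E(g_{i+1},g_{i+2}).
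\]
Summing over $i<J$, we see that one of these $g_i$ has the required properties.
\end{proof}

\part{Random walks near generic points}

In this part $\Gamma$, $M$ and $\mu$ are as in Theorem \ref{thm:walk}.

\section{Entropy at small scales}\label{sec:entropy}

Let $g$ be a metric on $TM$ and $\nu$ a probability measure. Let $H_j(\nu,g)$ be the entropy of $\nu$ with respect to the Voronoi partition of a maximal $2^{-j}$-separated subset of $(M,g)$. Put
\[
\mc H_k(\nu,g)=\frac1k\sum_{k\le j<2k}H_j(\nu,g).
\]
Once $j$ is large in terms of $g$, changing the separated set or moving the mass by at most $2^{-j}$ changes $H_j$ by a constant depending only on $n$. In particular $\mc H_k(\gamma\nu,g)=\mc H_k(\nu,\gamma^*g)+O(1)$. The next lemma says that $\mc H_k$ is almost convex in $g$.

\begin{lemma}\label{lem:convex}
There is $C=C(n)$ with the following property. Let $g_1,\dots,g_N$ be metrics at mutual distance at most $R$, let $b$ be their barycenter with weights $p_i$, and let $J\ge1$. If $k$ is large in terms of these data, then for every $\nu$
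\begin{align*}
|\mc H_k(\nu,g_1)-\mc H_k(\nu,g_2)|&\le C\,\nu(\dist(g_1,g_2))+C,\\
\mc H_k(\nu,b)&\le\sum_ip_i\,\mc H_k(\nu,g_i)+CR/\sqrt J+CJ .
\end{align*}
\end{lemma}

\begin{proof}
Cut $M$ into small pieces, with local multiplicity bounded in terms of $n$, so that near each piece all the metrics are almost constant in a chart. Up to $O(1)$, each $H_j$ is the entropy of this partition plus the average entropy of the conditional measures. It therefore suffices to treat a bounded random vector $X\in\R^n$ and constant norms. Write $h(g)$ for the corresponding $\mc H_k$. The first inequality follows by counting how many cells of one partition meet a cell of the other.

Given two norms, choose coordinates in which both are diagonal. The geodesic between them consists of the norms $(\sum4^{u_i}x_i^2)^{1/2}$, where $u$ runs over a segment. For $u\in\Z^n$, the value of $h$ at this norm differs by $O(1)$ from
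\[
\tilde h(u)=\frac1k\sum_{k\le j<2k}H\big(\lfloor2^{j+u_1}X_1\rfloor,\dots,\lfloor2^{j+u_n}X_n\rfloor\big).
\]
Submodularity of entropy gives $\tilde h(u\vee v)+\tilde h(u\wedge v)\le\tilde h(u)+\tilde h(v)$. Let $\one=(1,\dots,1)$. In the difference $\tilde h(u+\alpha\one)-\tilde h(u)$ only $2|\alpha|$ terms survive, and each is Lipschitz in $u$. On bounded sets this difference is therefore independent of $u$ up to $O(1/k)$.

Suppose that $\max_i(v_i-u_i)=\alpha+1\ge2$, and let $I$ be the set of indices where the maximum is attained. Submodularity applied to $u+\alpha\one$ and $v$ gives
\[
\tilde h(u+\one_I)+\tilde h(v-\one_I)\le\tilde h(u)+\tilde h(v)+O(1/k).
\]
This move, familiar from discrete convex analysis \cite{Mu}, preserves $u+v$ and brings the two points closer. After boundedly many moves, exchanging $u$ and $v$ when necessary, both points are within $O(1)$ of the midpoint. Hence, for large $k$, the function $h$ is midpoint convex up to a constant $C(n)$ on any given bounded set. By considering the point where $h$ most exceeds a chord, we see that it is convex along geodesics up to $2C(n)$.

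Let $Y_i$ be independent random norms with law $(p_i)$. Put $S_1=Y_1$, and let $S_i$ be the point at fraction $1/i$ of the way from $S_{i-1}$ to $Y_i$. Approximate convexity gives $\EE h(S_J)\le\EE h(Y_1)+CJ$. Sturm's law of large numbers \cite[Theorem 4.7]{St} gives $\EE\dist(S_J,b)^2\le R^2/J$. The second inequality now follows from the first.
\end{proof}

\begin{proposition}\label{prop:entropy}
There is $C_0$ with the following property. For every $\eta>0$ there are an integer $\ell\ge1/\eta$, a metric $g$, and a Lipschitz function $\beta:M\to[0,C_0]$ with $\mu(\beta)\le\eta$, such that for all large $k$ and all $\nu$
\begin{equation}\label{eq:entropy}
\sum_\gamma m^{*\ell}(\gamma)\,\mc H_k(\gamma\nu,g)\ge\mc H_k(\nu,g)-\ell\,\nu(\beta).
\end{equation}
\end{proposition}

\begin{proof}
Take $\ell$ even, and apply Lemma \ref{lem:harmonic} to $TM$ and $\mu$, with parameters $\ell/2$ and $J_1$. Write $\mc B=\mc B_{\ell/2}$. Applying the second inequality of Lemma \ref{lem:convex} twice bounds the left side of \eqref{eq:entropy} from below by $\mc H_k(\nu,\mc B^2g)-C(J_1\ell/\sqrt J+J)$. By the first inequality, \eqref{eq:entropy} holds for any
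\[
\beta\ge C\big(\dist(g,\mc B^2g)/\ell+J_1/\sqrt J+J/\ell\big).
\]
Choose $J_1$, then $J$, then $\ell$ large, and approximate the right side from above by a Lipschitz function.
\end{proof}

\begin{corollary}\label{cor:stiff}
There is $C$, independent of $\eta$, with the following property. Let $\delta\ge\eta$ and let $k$ be large. If $\nu(\beta)\le\delta$ and $\|P\nu-\nu\|_{3k}\le\delta/k$, then $\|s\nu-\nu\|_{k/2}\le C\sqrt\delta$ for all $s\in\Sigma$.
\end{corollary}

\begin{proof}
We have $\|P^i\nu-\nu\|_{5k/2}\le\ell\delta/k$ for $i\le\ell$. The partitions of level $j<2k$ have $2^{O(k)}$ cells. Transport and Fano's inequality therefore give
\[
\mc H_k(P^\ell\nu,g)\le\mc H_k(\nu,g)+C\delta\ell+C.
\]
Start the walk with law $\nu$, and compare this with \eqref{eq:entropy}. Since $\delta\ell\ge1$, there is $j\in[k,2k)$ such that the mutual information between $(s_1,\dots,s_\ell)$ and the level $j$ cell of $X_\ell$ is at most $C\delta\ell$.

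By the chain rule there are an index $i$ and a value $\gamma$ of $s_\ell\cdots s_{i+1}$ such that $s_i$ and the cell of $\gamma s_iX_{i-1}$ have mutual information at most $C\delta$. By Pinsker's inequality the measures $sP^{i-1}\nu$, $s\in\Sigma$, are within $C\sqrt\delta$ of each other on the pullback of the partition by $\gamma$. The cells of this pullback have diameter $o(2^{-k/2})$. The claim follows, since $\Sigma$ contains the identity and $P^{i-1}\nu$ is close to $\nu$.
\end{proof}

\section{Quiet points}\label{sec:quiet}

We first use property (T) to replace an almost invariant measure by one whose failure of invariance is exponentially small. Let $\mc P$ be a finite partition of $M$, and put $\mc P_R=\bigvee_{|\gamma|\le R}\gamma\mc P$. For a finite partition $\mc Q$, the Hellinger distance between positive measures is given by
\[
h_{\mc Q}(\lambda,\lambda')^2=\sum_{Q\in\mc Q}\big(\sqrt{\lambda(Q)}-\sqrt{\lambda'(Q)}\big)^2 .
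\]
It increases when $\mc Q$ is refined. For measures of bounded mass, the total variation distance on $\mc Q$ lies between $h_{\mc Q}^2$ and $Ch_{\mc Q}$. Write $h_R=h_{\mc P_R}$ and $E_R(\lambda)=\sum_{s\in\Sigma}h_R(s\lambda,\lambda)^2$.

\begin{lemma}\label{lem:correct}
There is an integer $C_2$, depending only on $\Gamma$ and $\Sigma$, with the following property. For every positive measure $\lambda$ and $R\ge C_2$ there is a positive measure $\lambda'$ with
\[
E_{R-C_2}(\lambda')\le\tfrac12E_R(\lambda),\qquad h_{R-C_2}(\lambda,\lambda')^2\le C_2E_R(\lambda).
\]
\end{lemma}

\begin{proof}
Put $E=E_R(\lambda)$. Choose $b$ so that the ball of radius $b$ contains $\Omega\cdot\Omega$, $\Omega$ and $\Sigma^{r_0+1}$. The quantity
\[
S_i=\sum_{|\gamma|,|\gamma'|\le b}h_i(\gamma\lambda,\gamma'\lambda)^2
\]
increases with $i$, and it is at most $CE$ for $i\le R-b$. Fix a small $\ve>0$. If $C_2$ is large, there is $i\in[R-C_2+b,R-2b]$ with $S_{i+b}-S_{i-b}\le\ve E$.

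Let $x_\gamma\in\ell^2(\mc P_i)$ be the square root of $\gamma\lambda$. For $|\gamma|\le b$, the partition $\gamma^{-1}\mc P_i$ lies between $\mc P_{i-b}$ and $\mc P_{i+b}$. So $\Delta\le\ve E$ in Lemma \ref{lem:localT}.

For a partition $\mc Q$ and a probability measure $q$ on the ball of radius $b$, define a measure on $\mc Q$ by
\[
\lambda[\mc Q,q](Q)=\Big(\sum_\gamma q(\gamma)\sqrt{\gamma\lambda(Q)}\Big)^2.
\]
Its mass is $|\lambda|-\frac12\sum q(\gamma)q(\gamma')h_{\mc Q}(\gamma\lambda,\gamma'\lambda)^2$. If $\mc Q$ refines $\mc Q'$, then $\lambda[\mc Q,q]\le\lambda[\mc Q',q]$ on $\mc Q'$, by the Cauchy--Schwarz inequality. If moreover both partitions lie between $\mc P_{i-b}$ and $\mc P_{i+b}$, these measures differ by at most $\ve E$ in total variation on $\mc Q'$.

Let $\lambda'$ be any measure which equals $\lambda[\mc P_i,m^{*r_0}]$ on $\mc P_i$. Then $h_i(\lambda,\lambda')^2\le CE$. On $s\mc P_i$ we have $s\lambda'=\lambda[s\mc P_i,sm^{*r_0}]$. On $\mc P_{i-1}$ this is within $2\ve E$ of $\lambda[\mc P_i,sm^{*r_0}]$. Hence
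\[
h_{i-1}(s\lambda',\lambda')\le\Big\|\sum_\gamma m^{*r_0}(\gamma)(x_{s\gamma}-x_\gamma)\Big\|+\sqrt{2\ve E}.
\]
For small $\ve$, Lemma \ref{lem:localT} gives $E_{i-1}(\lambda')\le E/2$.
\end{proof}

Put $c_0=\min(1/8,1/r_0)$ and $c=c_0/(4d)$.

\begin{definition}
Fix a Lipschitz function $f$. A point $y$ is \emph{$T$-quiet} if
\begin{itemize}
\item[(Q1)] $\|P^T\delta_y-P^{2T}\delta_y\|_{cT}\le1/T$, and
\item[(Q2)] for the walk from $y$, with probability at least $1-1/T$, the averages of $f(X_t)$ over $[0,T)$ and over $[T,2T)$ are both within $T^{-1/5}$ of $P^Tf(y)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:quiet}
There is an integer $C_1$, independent of $f$, with the following property. Let $\omega\in(0,1)$, and let $T$ be large in terms of $f$ and $\omega$. Suppose that a probability measure $\nu$ satisfies $\|s\nu-\nu\|_{C_1T}\le\omega$ for all $s\in\Sigma$. Then the walk started with law $\nu$ has $X_0,\dots,X_T$ all $T$-quiet with probability at least $1-C_1\sqrt\omega$.
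\end{proposition}

\begin{proof}
Let $\mc P$ be induced by a randomly translated grid of side $2^{-2cT}$ in $\R^d$, and put $R=(C_2+5)T$. Two points at distance $2^{-C_1T}$ are separated by $\mc P_R$ with probability at most $d(|\Sigma|\kappa)^R2^{2cT-C_1T}$. This tends to zero if $C_1$ is large. So we can choose the grid with $E_R(\nu)\le C\omega$.

Apply Lemma \ref{lem:correct} $T$ times. We obtain a measure $\nu'$ such that, in total variation on $\mc P_{5T}$,
\begin{equation}\label{eq:nuprime}
|\nu-\nu'|\le C\sqrt\omega,\qquad|s\nu'-\nu'|\le C2^{-T/2}\quad(s\in\Sigma).
\end{equation}
In particular $P^t\nu'$ is exponentially close to $\nu'$ on $\mc P_{3T}$ for $t\le2T$.

Let $\varphi$ be $\mc P$-measurable with $|\varphi|\le1$, and let $r\le2T$. Apply Lemma \ref{lem:localT} to $x_\gamma=(P^r\varphi)\circ\gamma^{-1}\in L^2(\nu')$, for which $\Delta\le C2^{-T/2}$. By induction on $r$,
\begin{equation}\label{eq:localgap}
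\|(P^r\varphi)\circ s-P^r\varphi\|_{L^2(\nu')}\le C2^{-c_0r},\qquad
\|P^{r'}\varphi-P^r\varphi\|_{L^2(\nu')}\le C2^{-c_0r}\quad(r\le r'\le2T).
\end{equation}

Let $\tilde f$ be $\mc P$-measurable and within $C2^{-2cT}$ of $f$, and put $r=\lceil T^{1/4}\rceil$. Let $\mc N$ be the set of points $y$ for which at least one of the following holds:
\begin{itemize}
\item $P^T\delta_y$ and $P^{2T}\delta_y$ differ by more than $1/(2T)$ on $\mc P$;
\item the walk from $y$ has $\max_{t\le2T}|P^r\tilde f(X_t)-P^T\tilde f(y)|>1/T$ with probability greater than $1/(2T)$.
\end{itemize}
The set $\mc N$ is $\mc P_{3T}$-measurable, and we claim that $\nu'(\mc N)=O(T^{-2})$. For the first condition, sum \eqref{eq:localgap} over the indicators of the $O(2^{c_0T/2})$ cells of $\mc P$. For the second, \eqref{eq:nuprime} and \eqref{eq:localgap} show that each increment $P^r\tilde f(X_{t+1})-P^r\tilde f(X_t)$ has mean absolute value $O(2^{-c_0r})$. So does $P^r\tilde f(X_0)-P^T\tilde f(X_0)$. Markov's inequality gives the claim.

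Every $y\notin\mc N$ is quiet. Property (Q1) is clear. For (Q2), the sum of $\tilde f(X_{t+r})-P^r\tilde f(X_t)$ over an interval of length $T$ splits into $r$ martingales according to $t\bmod r$. By Azuma's inequality it is $O(T^{3/4})$ outside an event of probability $o(1/T)$.

The probability of visiting $\mc N$ by time $T$ is a $\mc P_{4T}$-measurable function of the starting point, and its $\nu'$-integral is $O(1/T)$. We conclude by \eqref{eq:nuprime}.
\end{proof}

\section{Shortening a walk}\label{sec:short}

\begin{definition}
A \emph{$T$-walk} from $x$ is a random finite sequence of \emph{blocks}. Each block consists of $T$ steps of the random walk, with increments independent of the past. The first block starts at $x$. After each block, depending on the past and on independent randomness, the process either ends or starts a new block within distance $2^{-cT}$ of the last endpoint. Given a function $f$, a block is \emph{$a$-bad} if the average of $f$ over its first $T$ positions is at least $a$.
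\end{definition}

We fix the constants in the following order. Choose an integer $\rho$ with $c\rho\ge6C_1+2\log_2\kappa+c+1$. Choose $\delta>0$ so that $C_1(C\sqrt\delta)^{1/2}\le1/(4\rho)$, where $C$ is the constant of Corollary \ref{cor:stiff}. Put
\[
n_0=7+6C_1/\delta+2(C_0+2)/\delta .
\]
A $T$-walk is \emph{short} if its expected number of blocks is at most $n_0$.

\begin{proposition}\label{prop:shorten}
Let $\beta$ be given by Proposition \ref{prop:entropy} for some $\eta\le\delta$, and let $f$ be Lipschitz with $\beta\le f\le C_0+2$. Then the following holds for all large $T$, all $x\in M$ and all $a\le\delta/2$. If some short $\rho T$-walk from $x$ contains an $a$-bad block with probability $\mathsf p$, then some short $T$-walk from $x$ contains an $(a-T^{-1/10})$-bad block with probability at least $\mathsf p-C/T$.
\end{proposition}

\begin{proof}
\emph{Step 1: stopping.} Divide each block into $\rho$ blocks of length $T$. Their expected number is at most $\rho n_0$. By the pigeonhole principle, choose $a'\in[a-T^{-1/10},a]$ so that the expected number of blocks starting in
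\begin{equation}\label{eq:border}
\{y:\ |P^Tf(y)-a'|\le3T^{-1/5}\}
\end{equation}
is at most $1$. From now on, bad means $a'$-bad. End the process after the first bad block.

Let $\mf n$ be the expected sum of the Dirac masses at the starting points of the blocks. Let $q(y)$ be the probability that a block from $y$ is bad. Let $Q\delta_y$ be the law of its endpoint on the event that it is not bad. Then $\mathsf p\le\mf n(q)\le1$. Disintegrating the jumps gives a Markov kernel $J$, with displacements at most $2^{-c\rho T}$, such that $\tilde Q=JQ$ satisfies
\begin{equation}\label{eq:flow}
\mf n+\mf e=\delta_x+\tilde Q\mf n,\qquad\mf e\ge0,\qquad|\mf e|+\mf n(q)=1 .
\end{equation}
Here $\mf e$ records the runs that end without a bad block. If $|\mf n|\le n_0$ we are done, so assume that $n_0<|\mf n|\le\rho n_0$.

\emph{Step 2: most blocks start near quiet points.} Put $\nu=A_T\mf n/|\mf n|$. At most one block is bad, so
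\[
\nu(\beta)\le\nu(f)\le\delta/2+(C_0+2)/n_0\le\delta.
\]
By \eqref{eq:flow} we have $\|P^T\mf n-\mf n\|_{6C_1T}\le3$. Hence $\|P\nu-\nu\|_{6C_1T}\le3/(n_0T)\le\delta/(2C_1T)$. Apply Corollary \ref{cor:stiff} with $k=2C_1T$, and then Proposition \ref{prop:quiet}. The walk started with law $\nu$ meets a point that is not quiet within $T$ steps with probability at most $1/(4\rho)$. Since $P^T\mf n=P^{T-t}P^t\mf n$ for each $t<T$, the points that are not quiet have $P^T\mf n$-mass at most $|\mf n|/(4\rho)\le n_0/4$. So, except for mass $1+n_0/4$, the measure $\mf n$ is carried by points $y$ within $2^{-c\rho T}$ of a quiet point $y'$.

Consider two consecutive blocks from such a point $y$, with a jump given by $J$ between them. They follow the walk from $y'$ with the same increments to within $2^{-cT-T+1}$. The points of \eqref{eq:border} have $\mf n$-mass at most $1$. If $P^Tf(y)>a'+3T^{-1/5}$, then $q(y)\ge1/2$ by (Q2), so these points have $\mf n$-mass at most $2$. For the remaining points $y$, (Q1) and (Q2) give
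\begin{equation}\label{eq:removable}
\|\tilde Q^2\delta_y-\tilde Q\delta_y\|_{cT}\le C/T,\qquad(\tilde Q\delta_y)(q)\le1/T .
\end{equation}
Thus $\mf n=\mf n_1+\mf n_2$, where $|\mf n_1|\le4+n_0/4$ and $\mf n_2$ is carried by points satisfying \eqref{eq:removable}.

\emph{Step 3: removing $\mf n_2$.} Put $\mf n'=\delta_x+\tilde Q\mf n_1$. Then $|\mf n'|\le n_0$. By \eqref{eq:flow} and \eqref{eq:removable}, $\mf n'(q)\ge\mf n(q)-C/T$. Applying $\tilde Q$ to \eqref{eq:flow} gives
\[
\tilde Q\mf n'=\tilde Q\mf n_1+\tilde Q\mf e+(\tilde Q\mf n_2-\tilde Q^2\mf n_2).
\]
Hence $\|Q\mf n'-(\tilde Q\mf n_1+\tilde Q\mf e)\|_{cT}\le C/T$. Transport $Q\mf n'$ accordingly, and keep only the mass which arrives in $\tilde Q\mf n_1$. This gives a sub-Markov kernel $J'$, with displacements at most $2^{-cT}$, such that
\begin{equation}\label{eq:newflow}
\mf n'=\delta_x+\mf r+J'Q\mf n',\qquad\mf r\ge0,\qquad|\mf r|\le C/T .
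\end{equation}

Run a $T$-walk from $x$ which ends after a bad block, and otherwise jumps or ends according to $J'$. Its starting points have occupation measure $\mf n''=\sum_i(J'Q)^i\delta_x$. Since $\mf n''\le\mf n'$, this walk is short. For any positive measure $\lambda$, we have $\sum_i((J'Q)^i\lambda)(q)\le|\lambda|$. Iterate \eqref{eq:newflow} and use this for $\lambda=\mf r$ and for $\lambda=\mf n'$. We get
\[
\mf n''(q)\ge\mf n'(q)-|\mf r|\ge\mathsf p-C/T.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:base}
Let $f$ be Lipschitz, $a>\mu(f)$ and $\ve>0$. For arbitrarily large $T$ there is an open set $O$, with $\mu(O)>1-\ve$, such that every short $T$-walk from a point of $O$ contains an $a$-bad block with probability at most $\ve$.
\end{proposition}

\begin{proof}
Partition $M$ into finitely many cells of diameter at most $2^{-cT}$ with null boundaries. Call a cell exceptional if some short $T$-walk starting in it contains an $a$-bad block with probability greater than $\ve$. We show that the exceptional cells have total measure tending to zero. The interiors of the other cells then form $O$.

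Sample a point from $\mu$. If its cell is exceptional, run such a walk from that cell. Otherwise run the ordinary walk. Truncate or prolong the process so that it has exactly $N=\lceil2n_0/\ve\rceil$ blocks. The truncation costs at most $\ve/2$ in conditional probability. It therefore suffices to show that this process contains an $a$-bad block with probability tending to zero.

Put $k=\lfloor cT/3\rfloor$. Divide each block into a fixed number of equal \emph{windows}, of length $T'$ with $\kappa^{T'}\le2^{k/2}$. We let $T$ run over multiples of this number. Fix $\eta>0$, and take $\ell$, $g$ and $\beta$ from Proposition \ref{prop:entropy}. In the rest of the proof, $C$ does not depend on $\eta$ or $T$. Let $\nu_t$ be the law of the position at time $t$, and put
\[
\mc D_t=\mc H_k(\mu,g)-\mc H_k(\nu_t,g).
\]
Then $\mc D_0=O_\eta(1)$, and a jump or a single step changes $\mc D_t$ by $O_\eta(1)$. Let $[t,t+T')$ be a window. We use concavity of entropy, sum \eqref{eq:entropy} along the window, and average over the residue classes modulo $\ell$. This gives
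\begin{equation}\label{eq:deficit}
\mc D_{t+T'}\le\mc D_t+\sum_{u<T'}\nu_{t+u}(\beta)+O_\eta(1).
\end{equation}

Replace the position at time $t$ by a $\mu$-random point of its Voronoi cell of level $k$. This changes the path in the window by an exponentially small amount. The cells of each level have comparable volumes, and $H_j(\mu,g)-H_j(\nu_t,g)$ increases with $j$ up to $O_\eta(1)$. So the new law has relative entropy at most $\mc D_t+O_\eta(1)$ with respect to $\mu$. The Donsker--Varadhan inequality and \eqref{eq:LD}, with $\varphi=\theta_0\beta/C_0$, give
\[
\sum_{u<T'}\nu_{t+u}(\beta)\le C(\mc D_t+\eta T)+O_\eta(1).
\]
The number of windows is bounded. Together with \eqref{eq:deficit}, this gives $\mc D_t\le C\eta T+O_\eta(1)$ at the beginning of every window.

By \eqref{eq:LD}, the walk started from $\mu$ has $f$-average at least $(a+\mu(f))/2$ over a window with probability at most $Ce^{-T/C}$. The bound on relative entropy shows that, for our process, a given window has average at least $a$ with probability at most $C\eta+o(1)$. Every $a$-bad block contains such a window. Since $\eta$ is arbitrary, the proof is complete.
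\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Call the given function $f_0$, and assume that $|f_0|\le1/2$. Fix a small $a\le\min(\delta/2,\ve)$. By the mean ergodic theorem, choose $T_1$ so that $\varphi=|A_{T_1}f_0-\mu(f_0)|$ has $\mu(\varphi)<a/8$. Take $\beta$ with $\eta=a/8$. Choose a Lipschitz function $f$ with $\varphi+\beta\le f\le C_0+2$ and $\mu(f)<a/2$. Apply Proposition \ref{prop:base} with threshold $a/2$ and error $a$, obtaining a large $T$ and an open set $O$.

Let $x\in O$ and $j\ge0$. The first $\rho^jT$ steps of the walk from $x$ form a short $\rho^jT$-walk with one block. Apply Proposition \ref{prop:shorten} $j$ times. The losses in the threshold and in the probability are bounded by convergent geometric series. If $T$ is large, both sums are less than $a/2$, whatever $j$ is. So the original block is $a$-bad with probability at most $2a$, and $A_{\rho^jT}f(x)\le Ca$.

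Since $f\ge0$, it follows that $A_Sf(x)\le C\rho a$ for every $S\ge T$. Finally,
\[
|A_Sf_0(x)-\mu(f_0)|\le A_S\varphi(x)+T_1/S\le C\rho a+T_1/S.
\]
This is less than $\ve$ when $a$ is small and $S$ is large.
\end{proof}

\part{Regularity of invariant sections}

We return to the setting of Theorem \ref{thm:main}, with $\Gamma$ as in Section \ref{sec:super}.

\section{Local integrability}\label{sec:moments}

\begin{definition}
A nonempty $\Gamma$-invariant open set $U\subset M$ \emph{controls} a $\Gamma$-bundle $\mc E$ if the following holds. For every ergodic probability-preserving extension $Y\to(M,\mu)$ and every invariant measurable section $s$ of the pullback of $\mc E$, the function $|s|^8$ is integrable over each compact subset of $U$.
\end{definition}

By ergodicity, such a set $U$ has full measure.

\begin{proposition}\label{prop:moments}
\begin{itemize}
\item[(a)] Every continuous $\Gamma$-bundle is controlled by some $U$.
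\item[(b)] Let $U$ be a nonempty invariant open set. Suppose that every limit of measures $A_{T_i}\delta_{x_i}$ is invariant whenever $T_i\to\infty$ and the $x_i$ stay in a compact subset of $U$. Then $U$ controls every continuous $\Gamma$-bundle.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\ve=\frac1{10}\log(1/\theta)$. Suppose that $O\subset M$ has the following property: for all large $T$ and all nonzero vectors $v$ over $O$,
\begin{equation}\label{eq:drift}
\sum_\gamma m^{*T}(\gamma)\log\frac{|\gamma v|}{|v|}\ge-\ve T .
\end{equation}
Each logarithm is at most $CT$. Hence $|\gamma v|\ge e^{-2\ve T}|v|$ with probability at least some $p_0>0$ independent of $T$. Given $s$, choose $R$ so that $B=\{|s|>R\}\subset Y$ has measure less than $p_0/2$. If $y$ lies over $O$ and $|s(y)|>Re^{2\ve T}$, then $P^T\one_B(y)\ge p_0$. By the spectral gap, the set of such $y$ has measure at most $C\theta^{2T}$. So $|s|^8$ is integrable over $O$.

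For an invariant probability measure $\nu$, Lemma \ref{lem:harmonic} with $\ell=1$ gives a metric $g$ such that $b=\dist(g,\mc B_1^2g)$ has $\nu(b)<\ve/3$. Jensen's inequality for barycenters gives, for $v$ over $x$,
\[
\sum_\gamma m^{*2}(\gamma)\log|\gamma v|_g\ge\log|v|_{\mc B_1^2g}\ge\log|v|_g-b(x).
\]
So the left side of \eqref{eq:drift} is at least $-C-T\,A_Tb(x)$.

For (a), take $\nu=\mu$ and apply Theorem \ref{thm:walk} to $b$. We get \eqref{eq:drift} on a nonempty open set $O$, and we put $U=\Gamma O$. For (b), suppose that \eqref{eq:drift} fails along $T_i\to\infty$ at points $x_i$ of a compact subset of $U$. Taking for $\nu$ a limit of $A_{T_i}\delta_{x_i}$ gives a contradiction.
\end{proof}

For the rest of this part, fix a smooth $\Gamma$-bundle $\mc E$, and the objects $\mc F$, $Y$, $\sigma$, $\psi$ and $\nabla$ of Section \ref{sec:super} for the action of $\Gamma$. The order $r$ of the jets will be large. Fix a $K$-invariant inner product on $W$ and a smooth connection $\nabla_0$ on $\mc F$. Put
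\[
\Theta=1+\|\sigma\|+\|\sigma^{-1}\|+\|\nabla-\nabla_0\|.
\]
This is a function on $M$. The objects $\sigma$, $\sigma^{-1}$ and $\nabla$ are invariant sections of the pullbacks of $\Hom(W,\mc F)$, $\Hom(\mc F,W)$ and $\Hom(\mc F,J^1\mc F)$, where $J^1$ denotes the bundle of $1$-jets. Let $U$ control these three bundles, so that $\Theta\in L^8_{\rm loc}(U)$. We will prove the following.

\begin{proposition}\label{prop:sobolev}
Every invariant measurable section of $\mc E$ belongs to $W^{1,1}_{\rm loc}(U)$.
\end{proposition}

Call a curve \emph{admissible} if it lies in $U$ and $\Theta$ is locally integrable along it. Parallel transport $\Par$ for $\nabla$ is defined along admissible curves, and it is equivariant. We use the same terms for curves in the fibers of $\mc M$.

\section{Flows along the nonzero weights}\label{sec:flows}

Write $V=V^G\oplus V'$, where $V'$ is the sum of the nontrivial irreducible submodules.

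\begin{proposition}\label{prop:flows}
There is a basis of $V'$ each of whose elements $v$ has the following property. There are a measure-preserving flow $S_t$ on $\mc Y$, which preserves the fibers over $G/\Gamma$, and an endomorphism $B$ of $W$. For almost every $w$ there is a smooth admissible curve $c_w$. For each $t$ and almost every $w$, they satisfy
\[
p(S_tw)=c_w(t),\qquad\dot c_w(t)=\sigma_{S_tw}v,\qquad\sigma_{S_tw}=\Par_{c_w|[0,t]}\,\sigma_w\,e^{tB}.
\]
\end{proposition}

Fix a regular element $a\in A$ on which no nonzero weight of any $n$-dimensional representation of $G$ vanishes. There are only finitely many such weights. Put $\mathsf a=\pi(a)|_V$, and let $V^-$ be the subspace contracted by $\mathsf a$. Choose $\lambda_0,\lambda_1>0$, valid for all these representations, so that $\|\mathsf a|_{V^-}\|<e^{-\lambda_0}$ and $\|\mathsf a^{\pm1}\|<e^{\lambda_1}$ in a suitable norm. We take $r>\lambda_1/\lambda_0$.

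Identify the fibers of $\mc M$ with $M$ by means of a fundamental domain on which the distance to the identity and the word length of the return cocycle are integrable \cite{LMR,FM03}. Realize each $\psi_w$ as a polynomial map in normal coordinates. The logarithm of the size of $\psi_w$ and $\sigma_w^{-1}$ has integrable increments under each element of $A$. So this size grows subexponentially along almost every orbit, as do the $C^k$ norms of the fiber maps. The next lemma is a simple case of nonuniform normal forms; compare \cite{KalSad}.

\begin{lemma}\label{lem:charts}
For almost every $w$ there is a smooth injective immersion $\phi_w$ of $V^-$ into the fiber of $p(w)$, with $\phi_w(0)=p(w)$ and derivative $\sigma_w|_{V^-}$ at $0$. Its image is the set of points of that fiber which are exponentially asymptotic to $p(w)$ under $a$. We have $g\phi_w=\phi_{gw}\pi(g)$ for $g\in A$. If $w$ and $w'$ are typical and $p(w')\in\phi_w(V^-)$, then $\phi_w^{-1}\phi_{w'}$ is a polynomial diffeomorphism of degree at most $r$.
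\end{lemma}

\begin{proof}
In the charts $\psi_{a^iw}$, the fiber maps of $a$ take the form $\mathsf a+R_i$ on balls of subexponentially small radius. The $R_i$ have zero $r$-jet at the origin and subexponential $C^k$ norms. For small $v\in V^-$ we look for an orbit $\mathsf a^iv+e_i$ with $\sup_ie^{\lambda_1i}|e_i|<\infty$. This amounts to solving
\[
e_i=-\sum_{j\ge i}\mathsf a^{i-j-1}R_j(\mathsf a^jv+e_j).
\]
The maps $u\mapsto e^{\lambda_1j}R_j(e^{-\lambda_0j}u)$ are bounded in every $C^k$ norm on a fixed ball, and have zero derivative at the origin. The implicit function theorem in the weighted sequence space gives a solution which is smooth in $v$ and is $O(|v|^2)$. Put $\phi_w(v)=\psi_w(v+e_0)$.

Two distinct orbits that converge exponentially to the orbit of $p(w)$ cannot approach each other at the rate $e^{-\lambda_1i}$. So the asymptotic condition determines $\phi_w(v)$, and conversely it determines $v$. This gives equivariance and injectivity, and it extends $\phi_w$ to $V^-$ by iteration.

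Any orbit $u_i$ which decays exponentially satisfies $u_{i+1}=\mathsf au_i+O(e^{o(i)}|u_i|^{r+1})$. Substituting the rate of decay into this relation repeatedly, we get $u_i=O(e^{-\lambda_0i})$. Then $u_i=\mathsf a^iv+O(e^{-\lambda_1i})$ for some $v\in V^-$. This identifies the image.

Finally, $\phi_w^{-1}\phi_{w'}$ is the pointwise limit on $V^-$ of the maps $\mathsf a^{-i}\psi_{a^iw}^{-1}\psi_{a^iw'}\mathsf a^i$. Their derivatives of order $r+1$ tend to zero locally uniformly. The same holds with $w$ and $w'$ exchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flows}]
Let $\chi$ be a weight with $\chi(a)<0$, and let $V_\chi\subset V^-$ be the sum of the weight spaces of its positive multiples. The translates $\pi(g)V_\chi$ span $V'$, and conjugating a flow by $g\in G$ replaces $v$ by $\pi(g)v$. So it suffices to treat $v\in V_\chi$.

Since each simple factor has rank at least two, a generic $b\in\ker\chi$ has a nontrivial component in each factor. Fix such a $b$. It is ergodic on $\mc Y$, and its fixed space in $V^-$ is $V_\chi$.

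\emph{Step 1: for each $v\in V_\chi$, the point $\phi_w(v)$ has law $\bar\mu$.} We use the absolute continuity of coarse Lyapunov foliations. The fiberwise stable manifolds of the elements $g\in A$ with $\chi(g)<0$ intersect in smooth leaves tangent to $\sigma V_\chi$. Every $\bar\mu$-null set meets almost every leaf in a set of zero leaf volume. See \cite{BRHW23}, and \cite[Part II]{RHW} for its use on the suspension.

By equivariance, $\phi_w(V_\chi)$ lies in the leaf of $p(w)$, and it has the same dimension. So the average of the laws of $\phi_w(v)$ against a probability density on $V_\chi$ is absolutely continuous with respect to $\bar\mu$. Each of these laws is $b$-invariant. Since $\bar\mu$ is ergodic, almost all of them equal $\bar\mu$. By continuity in $v$, they all do.

\emph{Step 2: lifts.} The event that $t\mapsto\phi_w(tv)$, $0\le t\le1$, is admissible is $b$-invariant. For small $v$ it has positive measure, by Step 1. So it has full measure, and by equivariance under $a$ the same holds for all $v\in V_\chi$.

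For $w'$ over $\phi_w(v)$, consider the matrix $\sigma_{w'}^{-1}\Par\,\sigma_w\in\GL(W)$, with transport along this curve. Its class in $K\backslash\GL(W)$ depends only on $w$, and $b$ conjugates it by $\pi(b)$. By recurrence and ergodicity, the matrix commutes with $\pi(b)$ and its class is constant. Choose a representative of the class, and let $S(w)$ be the unique $w'$ which realizes it. The map $S$ commutes with $b$. It sends the measure of $\mc Y$ to a $b$-invariant lift of $\bar\mu$. An ergodic compact group extension has only one such lift, so $S$ preserves the measure.

\emph{Step 3: a Lie group.} Let $\mc G$ be the set of measure-preserving maps $S$ of $\mc Y$ which commute with $b$ and satisfy $p(Sw)=\phi_w(v_S)$ for some $v_S\in V_\chi$. Every vector of $V_\chi$ occurs. By ergodicity, it determines $S$ up to a constant element of $K$.

By Lemma \ref{lem:charts} and (R2), the polynomial map $\tau_S=\phi_w^{-1}\phi_{Sw}$ does not depend on $w$, and it commutes with $\pi(b)$. So it restricts to a diffeomorphism of $V_\chi$. Thus $\mc G$ is closed under composition, with $v_{S'S}=\tau_S(v_{S'})$. If $v_{S'}=\tau_S^{-1}(0)$, then $S'S\in K$. Hence $\mc G$ is a group.

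It is a standard Borel group. Lebesgue measure on $V_\chi$ and Haar measure on $K$ give it a measure which is quasi-invariant under right translations. By the Mackey--Weil theorem \cite{Ma57}, it is locally compact, and its Borel homomorphisms into Polish groups are continuous. It acts transitively on $V_\chi$ by diffeomorphisms, with stabilizer $K$. So it is a Lie group and this action is smooth \cite{MZ}.

\emph{Step 4: the flow.} Given $v\in V_\chi$, choose a one-parameter subgroup $S_t$ of $\mc G$ such that $v_{S_t}$ has derivative $v$ at $t=0$. Put $c_w(t)=\phi_w(v_{S_t})$. Then $c_w(t+u)=c_{S_tw}(u)$, which gives the formula for $\dot c_w$. As in Step 2, short segments of $c_w$ are almost surely admissible, and hence so is $c_w$. By (R2), the matrix $\sigma_{S_tw}^{-1}\Par_{c_w|[0,t]}\sigma_w$ does not depend on $w$. It is then a measurable homomorphism in $t$, so it has the form $e^{-tB}$.
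\end{proof}

\section{Weak derivatives}\label{sec:sobolev}

Let $E^0=\sigma V^G\subset TM$. Let $\mc E=\mc E^0\oplus\mc E'$ be the measurable splitting given by the $G$-fixed vectors of $W_1$ and their invariant complement. The \emph{adapted norm} $|v|_*=|\sigma^{-1}v|$ is $\Gamma$-invariant on $E^0$ and on $\mc E^0$. Fix an invariant measurable section $s$ of $\mc E$. By (R1), $\sigma^{-1}s$ is a constant $G$-fixed vector.

\begin{lemma}\label{lem:central}
Let $\mathbf P$ be a finite measure on rectifiable arcs which lie in a compact subset of $U$ and are tangent to $E^0$. Suppose that the distributions of the endpoints $c^-$ and $c^+$ are absolutely continuous, and that the integral of the arclength measures has a density in $L^4(\mu)$. Let $u=\alpha(s)$, where $\alpha$ is a smooth section of $\mc E^*$. Then for almost every arc $c$
\[
|u(c^+)-u(c^-)|\le C\int_c\Theta^2,
\]
where $C$ does not depend on $\mathbf P$.
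\end{lemma}

\begin{proof}
Almost every arc is admissible. We first show that parallel transport along these arcs preserves the splitting $\mc E^0\oplus\mc E'$.

Choose a compact set $Z\subset U$ with $\mu(Z)>9/10$ on which $\Theta$ is bounded, and a compact neighborhood $Z_1\subset U$ of $Z$. There is $\ve_1>0$ with the following property: an arc $c$ which starts in $Z$ and satisfies
\begin{equation}\label{eq:shortarc}
\int_c\one_{Z_1}\Theta^2\,|\dot c|_*\le\ve_1
\end{equation}
stays in $Z_1$ and has uniformly bounded parallel transport. Put $\ve_2=\ve_1/(10\,\mu(\one_{Z_1}\Theta^2))$.

Consider any probability measure on admissible arcs tangent to $E^0$ of adapted length at most $\ve_2$. Assume that the distributions of the two endpoints and of adapted arclength have densities in $L^2(\mu)$. Move the arc by an independent element $\gamma$ with law $m^{*t}$. As $t\to\infty$, the three densities converge in $L^2(\mu)$ to constants, and the third constant is at most $\ve_2$. So for large $t$, with probability greater than $1/2$, the arc $\gamma c$ has both endpoints in $Z$ and satisfies \eqref{eq:shortarc}.

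Let $\mathsf M(c)\in\GL(W)$ be the matrix of $\Par_c$ in frames from $Y$ at the endpoints. On the event above, $\mathsf M(\gamma c)$ is uniformly bounded. Up to factors in $K$, we have $\mathsf M(\gamma c)=\pi(\gamma)\mathsf M(c)\pi(\gamma)^{-1}$. By (R3), $\mathsf M(c)$ commutes with $\pi(G)$ with positive probability.

Now cut the arcs of $\mathbf P$ at points distributed according to arclength. Any family of positive measure of the resulting subarcs has a subfamily of positive measure with densities in $L^2$. Indeed, we may bound the length of the original arc and the densities at the endpoints, and the density of adapted arclength is in $L^2$ because $\Theta\in L^4_{\rm loc}(U)$. So the subarcs of adapted length at most $\ve_2$ whose matrix does not commute with $\pi(G)$ form a null family. Consequently, in a parallel trivialization along almost every arc, the splitting takes one and the same value at almost every point and at both endpoints.

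Let $p^0$ be the projection onto $\mc E^0$, and let $\nabla^0$ denote covariant differentiation in the directions of $E^0$. For a smooth section $\zeta$ of $\mc E$ with compact support in $U$, we may project the fundamental theorem of calculus to $\mc E^0$. In a parallel trivialization along $c$, this gives
\begin{equation}\label{eq:FTC}
p^0\zeta(c^+)-p^0\zeta(c^-)=\int_cp^0\nabla^0_{\dot c}\,\zeta .
\end{equation}
The sections $p^0\zeta$ and $p^0\nabla^0\zeta$ are square integrable for the adapted norms. The group $\Gamma$ acts unitarily on both Hilbert spaces and commutes with $p^0$ and $\nabla^0$.

The sections $p^0\zeta$ are dense in $L^2(\mc E^0)$, and the space of invariant sections is finite-dimensional. So we can choose $\zeta$ for which the orthogonal projection of $p^0\zeta$ onto that space is $s$. By the spectral gap, $p^0P^t\zeta\to s$ and $p^0\nabla^0P^t\zeta\to s'$ exponentially fast in $L^2$, where $s'$ is an invariant section. The adapted norm of $s'$ is constant.

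The product of $\Theta^2$ with the density of arclength is in $L^2$. So for almost every arc we can apply \eqref{eq:FTC} to $P^t\zeta$ and pass to the limit. The same applies to subarcs. Thus $s$ agrees, almost everywhere on $c$ and at the endpoints, with an absolutely continuous section whose covariant derivative is $s'(\dot c)$. Since $|s|\le C\Theta$, $|s'(\dot c)|\le C\Theta^2|\dot c|$ and $\|\nabla-\nabla_0\|\le\Theta$, the lemma follows.
\end{proof}

We will use Smirnov's decomposition theorem \cite[Theorem C]{Sm} in the following form. Let $\mathbf X$ be a compactly supported vector measure in $\R^d$ whose divergence is a measure. Then there is a finite measure $\mathbf P$ on rectifiable arcs in the support of $\mathbf X$, tangent to $\mathbf X$, such that
\[
\dv\mathbf X=\int(\delta_{c^-}-\delta_{c^+})\,d\mathbf P,\qquad|\dv\mathbf X|=\int(\delta_{c^-}+\delta_{c^+})\,d\mathbf P,
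\]
and such that the integral of the arclength measures is at most $|\mathbf X|$. In this statement the bars denote variation measures.

\begin{proof}[Proof of Proposition \ref{prop:sobolev}]
Let $F$ be a smooth vector field with compact support in $U$, and let $u=\alpha(s)$ be as in Lemma \ref{lem:central}. Divergences are taken with respect to $\mu$. Let $\mc Y_0\subset\mc Y$ be the part lying over a bounded subset, of positive measure, of the fundamental domain. Its normalized measure projects to $\mu$. It is preserved by the flows of Proposition \ref{prop:flows}, which correspond to a basis $(v_j)$ of $V'$. On $\mc Y_0$ write
\[
F=F^0+\sum_jf_j\,\sigma v_j,\qquad F^0\in E^0 .
\]
The field $F^0$ is defined on $M$. We have $|F^0|\le C\Theta^2|F|$ and $|f_j|\le C\Theta|F|$.

Let $\xi_j$ denote differentiation along the $j$-th flow. By the formula for $\sigma_{S_tw}$, the functions $f_j$ and $u$ are absolutely continuous along almost every orbit, and
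\[
|\xi_jf_j|\le C\Theta^3(|F|+|\nabla_0F|),\qquad|\xi_ju|\le C\Theta^3 .
\]
Let $\varphi$ be either a smooth function on $M$ or the function $u$. Then $\varphi f_j$ and $\xi_j(\varphi f_j)$ are integrable. Since the flow preserves the measure,
\begin{equation}\label{eq:parts}
\int f_j\,\xi_j\varphi=-\int\varphi\,\xi_jf_j .
\end{equation}

For smooth $\varphi$, this identity says that, in the sense of distributions,
\begin{equation}\label{eq:div}
\dv F^0=\dv F-\sum_j\EE(\xi_jf_j\mid M).
\end{equation}
The right side is an integrable function. So Smirnov's theorem applies to $F^0\mu$, and the resulting measure satisfies the hypotheses of Lemma \ref{lem:central}. Hence
\[
\Big|\int u\,\dv F^0\,d\mu\Big|\le C\int\Theta^2|F^0|\,d\mu\le C\int\Theta^4|F|\,d\mu .
\]
Multiply \eqref{eq:div} by $u$, and use \eqref{eq:parts} with $\varphi=u$. We obtain
\[
\Big|\int u\,\dv F\,d\mu\Big|\le\Big|\int u\,\dv F^0\,d\mu\Big|+\sum_j\int|f_j\,\xi_ju|\le C\int\Theta^4|F|\,d\mu .
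\]
Therefore the distributional gradient of $u$ on $U$ is a function bounded by $C\Theta^4$.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $s$ be an invariant measurable section of a smooth $\Gamma$-bundle.
\begin{itemize}
\item[(a)] For every finite $k$, the section $s$ agrees almost everywhere with a $C^k$ section on some invariant open set of full measure.
\item[(b)] If $U$ controls every $\Gamma$-bundle, then $s$ agrees almost everywhere with a $C^\infty$ section on $U$.
\end{itemize}
\end{corollary}

\begin{proof}
By Proposition \ref{prop:sobolev}, $s$ has a weak $1$-jet. This is an invariant measurable section of the smooth bundle $J^1\mc E$, so the proposition applies again. Iterate, using Proposition \ref{prop:moments}(a) at each stage in case (a), and apply the Sobolev embedding theorem.
\end{proof}

\part{Classification}

\section{The homogeneous model}\label{sec:model}

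We now prove Theorems \ref{thm:main} and \ref{thm:sections}. Apply Section \ref{sec:super} to the action of $D$, with $\mc E=0$. Then $Y$ is a measurable $K$-reduction of the frame bundle of $M$. The group $D$ acts on it by $\sigma\mapsto g\sigma\pi(g)^{-1}$.

\subsection{The coframe}
Since $K$ is compact, there is a finite sum $\mathbb T$ of tensor spaces of $V$ such that $K$ is the pointwise stabilizer of $\mathbb T^K$ in $\GL(V)$. The space $\mathbb T^K$ is a $G$-module. The frames of $Y$ define an invariant section of $\Hom(\mathbb T^K,\mathbb T(TM))$, and this section determines $Y$.

By Corollary \ref{cor:regular}(a), this section and the connection $\nabla$ are $C^{10}$ on an open set of full measure. The homomorphisms induced by frames form a locally closed subbundle, so the section takes values in it on a smaller open set of full measure. Let $U$ be the largest open set with these properties. It is $D$-invariant. From now on, $Y$ denotes the resulting $C^{10}$ principal $K$-bundle over $U$.

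Let $\mf k$ be the Lie algebra of $K$, and choose a projection $\mf{gl}(V)\to\mf k$ that commutes with $\pi(G)$ and $K$. The tautological form and the projected connection form make up a coframe
\[
\vartheta:TY\to\mf h:=V\oplus\mf k .
\]
It is equivariant under $D\times K$, where $G$ acts trivially on $\mf k$. By (R1), its structure function is constant and $G$-invariant. So the vector fields $\vartheta^{-1}(\xi)$, $\xi\in\mf h$, form a Lie algebra on which $G\times K$ acts by automorphisms. They generate a locally simply transitive local action of a simply connected Lie group $H$. By ergodicity, the volume defined by $\vartheta$ is proportional to the measure of $Y$.

\subsection{Integrating the local action}
The vector fields need not be complete. We show that the local action nevertheless extends to a measurable action of $H$.

Choose a plane $\mf b\subset\operatorname{Lie}(A)$ whose nonzero elements have a nonzero component in each simple factor. For $b\in\mf b\setminus\{0\}$, let $\mf q_b\subset\mf h$ be the sum of the weight spaces whose weights are nonnegative on $b$. This is a subalgebra, and only finitely many such subalgebras occur.

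The elements of $\mf h$ define vector fields along the fibers of $\mc Y$, and $g\in G$ carries the field $\xi$ to the field $g\xi$. Give $\mf h$ a norm for which the weight spaces are orthogonal. Consider the set of $w\in\mc Y$ at which the flow of every $\xi\in\mf q_b$ with $|\xi|\le\ve$ exists up to time one. For small $\ve$ it has positive measure. The ergodic element $\exp b$ maps it into itself, so it has full measure.

Restrict to a typical fiber of $\mc Y$, and conjugate $\mf b$ accordingly. We may thus assume that, for every $b$, the local action of a fixed neighborhood of the identity in $Q_b=\exp\mf q_b$ is defined at almost every point of $Y$. Denote these maps by $S_q$. They are invertible almost everywhere and have constant Jacobian, so they preserve the measure. They satisfy $S_{qq'}=S_qS_{q'}$ for small $q,q'\in Q_b$.

Since $\mf h=\mf q_b+\mf q_{-b}$, each small $h\in H$ can be written as $h=qq'$ with $q\in Q_b$ and $q'\in Q_{-b}$ small. Put $S^b_h=S_qS_{q'}$. Two such factorizations differ by a small element of $\exp(\mf q_b\cap\mf q_{-b})$, so $S_h^b$ is well defined.

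If $b'$ is close to $b$, then $\mf q_{\pm b'}\subset\mf q_{\pm b}$, and therefore $S^{b'}_h=S_h^b$. Since $\mf b\setminus\{0\}$ is connected, $S_h=S^b_h$ does not depend on $b$. It follows that $S_{qh}=S_qS_h$ for small $q$ in any $Q_b$, and hence that $S_{h'h}=S_{h'}S_h$ for all small $h$ and $h'$. So $S$ extends to a measure-preserving action of $H$, which extends the local action.

\subsection{The conjugacy}
By Mackey's theorem \cite{Ma62}, there is a measure isomorphism $\Psi$ from $Y$ to a standard Borel $H$-space $N$ which realizes $S$. Write $h\cdot y$ for the local action. Then $\Psi(h\cdot y)=h\Psi(y)$ for almost every $y$ and almost every small $h$. The local orbits are open, and the local orbit maps are injective. So almost every $H$-orbit in $N$ has positive measure and discrete stabilizer. We may therefore take $N$ to be a countable disjoint union of quotients of $H$ by lattices.

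Near each point of $Y$, the map $\Psi$ agrees almost everywhere with a $C^1$ local diffeomorphism $h\cdot y\mapsto h\Psi(y)$. These local maps fit together. A local diffeomorphism which is injective almost everywhere is injective. So $\Psi$ is a diffeomorphism of $Y$ onto an open subset of $N$ of full measure.

Let $g\in D\times K$ and $\xi\in\mf q_b$. The fields $\xi$ and $g\xi$ are both complete almost everywhere, and $\Psi$ carries their flows to translations. Hence $gS_{\exp\xi}g^{-1}=S_{\exp g\xi}$. The elements $\exp\xi$ generate $H$, so $H\ltimes(D\times K)$ acts smoothly on $N$ and $\Psi$ is equivariant. By ergodicity, this action is transitive.

The infinitesimal generators of $K$ on $Y$ belong to $\mf h$. If $D=G$, the same is true of the generators of $G$: evaluating $\vartheta$ on them gives an equivariant map $Y\to\Hom(\operatorname{Lie}G,\mf h)$, which is constant by (R1). Let $L$ be the quotient of $H\ltimes(D\times K)$ by the identity component of the kernel of its action. The Lie algebra of $L$ is then $\mf h$, so $N=L/\Lambda$ for a lattice $\Lambda$. The images of $D$ and $K$ in $L$ commute, and $K$ acts freely on $\Psi(Y)$. Dividing by $K$ gives the conjugacy of Theorem \ref{thm:main}, so far of class $C^1$.

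\subsection{Regularity of the conjugacy}
The adjoint action of $\Gamma$ on $\mf h$ is the restriction of a representation of $G$. So Theorem \ref{thm:BQ} applies to $N$, with $S=N\setminus\Psi(Y)$.

Let $T_i\to\infty$, and let $x_i$ stay in a compact subset of $U$. Lift the $x_i$ to $\Psi(Y)$. Every limit of the corresponding averages is an invariant probability measure carried by $\Psi(Y)$. The map $p\circ\Psi^{-1}$ is continuous and equivariant on this open set. Hence every limit of $A_{T_i}\delta_{x_i}$ in $M$ is invariant.

By Proposition \ref{prop:moments}(b), $U$ controls every $\Gamma$-bundle. Corollary \ref{cor:regular}(b) now gives Theorem \ref{thm:sections}. In particular the bundle $Y$ and the connection $\nabla$ are $C^\infty$ over $U$. The coframe $\vartheta$ and the map $\Psi$ are therefore $C^\infty$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
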